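\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\df}[1]{\emph{#1}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Extract}{\mathrm{Extract}}
\newcommand{\Update}{\mathrm{Update}}

\begin{document}

\title{Circuits Resisting Worst-Case Faults\\ With Additive Overhead}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
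We consider Boolean circuits in which an adversary who knows the input may
corrupt any $k$ gates.
The known methods of protecting an arbitrary circuit of size $s$ use at least
$ks$ gates.
Given a circuit of size $s$ with $n$ inputs, of any depth, we construct a
fault-tolerant version of size $s+kn+k^{2}$, up to a polylogarithmic factor.
This holds for arbitrary faults when the result is read by majority, and for
short-circuit faults with a single output and no reliable gates.
Up to the same factor, the size is optimal for every function of $n$ essential
variables and circuit complexity $s$ whenever $k\le\max(n,\sqrt{s})$.
\end{abstract}

\section{Introduction}

\subsection{The problem}

How many gates does it take to compute a Boolean function if an adversary may
corrupt any $k$ of them?
A circuit of size $s$ can be run in $2k+1$ copies, followed by a vote.
The basic question is whether the factor $k$ is necessary.

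Here we show that it is not.
Apart from a polylogarithmic factor, the price of $k$ faults is additive, and it
does not depend on the size or depth of the protected circuit.

The study of circuits with unreliable gates goes back to
von Neumann~\cite{vN}.
For independent random faults a logarithmic factor in size is enough~\cite{DO}.
For worst-case faults one must make some provision for the last gate, and two
conventions are in use.
In the theory of self-correcting circuits, a few gates are taken to be reliable.
Kirienko~\cite{Kir} and Uhlig~\cite{Uhl} showed that protection is then
asymptotically free for the hardest functions of $n$ variables.
Their circuits have exponential size, so this says nothing about protecting a
given small circuit.
Kleitman, Leighton and Ma~\cite{KLM} instead let every gate fail, but only by a
\df{short circuit}, which makes it repeat one of its inputs.
They obtained size
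\begin{equation}\label{eq:KLM}
  O(ks+k^{\log_{2}3}).
\end{equation}
To our knowledge the product $ks$ has not been improved for general circuits,
under either convention.

Later work on short circuits allows a constant fraction of faults on every path,
in formulas~\cite{KLR,BEGY}, in circuits of polylogarithmic depth~\cite{KS}, and,
at quasi-polynomial size, in general circuits~\cite{EHK}.
The last of these papers opens with the question whether a resilient circuit can
have size roughly comparable to that of the original.
We answer it for the fault budget of~\cite{KLM}, a bound on the total number.

Our starting point is the Turing machine of \c{C}apuni and G\'acs~\cite{CG},
which resists isolated bursts of faults.
It keeps its data encoded in \df{colonies} and proceeds in \df{work periods}.
A burst may ruin whatever is being computed at the moment, but it leaves valid
traces around it.
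The machine first restores the \emph{structure} of the damaged area, without
regard to its content, and leaves the content to a separate mechanism.
It is meant as one level of a hierarchy like that of~\cite{Gacs}.
We carry this organization over to circuits and stack the levels.
A burst will be a collection of faults large enough to defeat the level below.

\subsection{Simulating layer by layer}

A natural attempt is to pack the values of each layer into codewords and to
compute on those.
This is the method of Spielman~\cite{Spi}, and of Damg{\aa}rd, Ishai and
Kr{\o}igaard~\cite{DIK} in multiparty computation.
(For adversarial faults with a budget for each layer, see~\cite{GS} and the
recent~\cite{ABG}.)
It works well for shallow, wide circuits, and we will use it for those.
But a simulation that protects every layer separately spends more than $k$ gates
on every layer.
When the depth is comparable to $s$, we are back at $ks$.

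We will not protect every step to the full extent.
The computation is cut into $\rho^{2}$ segments, where $\rho$ is logarithmic.
A work period attempts one segment, using a circuit that resists only about
$k/\rho$ faults.
So the adversary can ruin at most $\rho$ attempts.
Finding the first wrong value in the trace of a computation is a shallow task,
however deep the computation was, and this task gets full protection.
It determines the segment to be attempted next.
Hence $\rho^{2}+\rho$ work periods are enough, and one level of the hierarchy
multiplies the cost by only $1+1/\rho$.
Repeating just the failed segments is an idea familiar from multiparty
computation~\cite{HMP}.

Two difficulties remain.
The wiring of a circuit is fixed, while the segment to be attempted depends on
the faults; we therefore treat the protected circuit as data.
Also, a ruined attempt need not return anything close to a codeword; a recovery
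procedure will turn it into one.

\subsection{Circuits}

\begin{definition}[Circuit]
A \df{circuit} is an acyclic directed graph whose sources are the variables
$x_{1},\dots,x_{n}$.
The other nodes are \df{gates}: AND and OR with two inputs, and NOT with one.
Fan-out is not restricted.
The \df{size} is the number of gates, and $L(f)$ is the least size of a circuit
computing $f:\{0,1\}^{n}\to\{0,1\}$.
\end{definition}

\begin{definition}[Fault]
A \df{fault} at a gate replaces the bit computed there by an arbitrary bit, which
is then passed to all gates reading this gate.
It is a \df{short circuit} if the new bit is the value of one of the inputs of
the gate.
Any gate may be faulty, including the NOT gates.
The places and the values of the faults may depend on $x$.
\end{definition}

A corrupted wire needs no separate treatment, since it amounts to a fault of the
gate it enters.

\begin{definition}[Fault tolerance]
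A circuit with $2k+1$ output gates computes $f$ \df{masking $k$ faults} if, for
every $x$ and every choice of at most $k$ faults, the majority of the outputs is
$f(x)$.
A circuit with one output computes $f$ \df{resisting $k$ short circuits} if, for
every $x$ and every choice of at most $k$ short circuits, the output is $f(x)$.
\end{definition}

\subsection{Codes}

Let $\F$ be a field with $2^{q}$ elements.
An element is carried by $q$ wires, in such a way that $0$ and $1$ can be told
apart by the first wire.
Fix distinct points $\alpha_{1},\dots,\alpha_{m}\in\F$.
The \df{table} of a polynomial $p(u)$ is the word $(p(\alpha_{i}))_{i\le m}$, and
the table of $p(u,v)$ is the array $(p(\alpha_{i},\alpha_{j}))_{i,j\le m}$.
We need two known results on these Reed--Solomon codes.
The first follows from fast polynomial arithmetic and the decoding algorithms
of~\cite{Jus,Sar}; it is also used in~\cite{Spi}.

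\begin{fact}[Coding]\label{fact:RS}
For $d\le m$, each of the following is done by a circuit of size
$m(q+\log m)^{O(1)}$.
\begin{enumerate}[\upshape (a)]
\item Computing the table of a polynomial of degree $<d$ from its values at
  $\alpha_{1},\dots,\alpha_{d}$.
\item Computing the table of a polynomial of degree $<d$ from any word that
  differs from this table in at most $(m-d)/2$ places.
\end{enumerate}
\end{fact}

The second is the bivariate testing theorem of Polishchuk and
Spielman~\cite{PS}.

\begin{fact}[Testing]\label{fact:PS}
Let $R,C$ be $m\times m$ arrays over $\F$ such that every row of $R$ and every
column of $C$ is the table of a polynomial of degree $\le d$.
Suppose that $R$ and $C$ differ in fewer than $\delta^{2}m^{2}$ entries, where
$m>2\delta m+2d$.
Then there is a polynomial of degree $\le d$ in each of two variables whose table
differs from $R$ in at most $2\delta^{2}m^{2}$ entries.
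\end{fact}

\subsection{The result}

Given $s,n,k\ge 1$, put $\ell=\lceil\log_{2}(s+n+k)\rceil$.
Throughout, $\tO(t)$ denotes a quantity bounded by $t\ell^{c}$ for an absolute
constant $c$.

\begin{theorem}[Main]\label{thm:main}
Let $f:\{0,1\}^{n}\to\{0,1\}$ be computed by a circuit of size $s$, and let
$k\ge 1$.
Then there are
\begin{enumerate}[\upshape (a)]
\item a circuit that computes $f$ masking $k$ faults,
\item a circuit that computes $f$ resisting $k$ short circuits,
\end{enumerate}
both of size $\tO(s+kn+k^{2})$.
\end{theorem}

For example, a circuit of size $n^{3}$ can be protected against $n^{3/2}$ faults
with $\tO(n^{3})$ gates, where~\eqref{eq:KLM} gives $n^{9/2}$.
The terms $s$ and $kn$ are both unavoidable, so we obtain the following.

\begin{corollary}[Optimal size]\label{cor:opt}
Let $f$ depend on all of its $n\ge2$ variables, and let
$1\le k\le\max(n,\sqrt{L(f)})$.
The least size of a circuit that computes $f$ masking $k$ faults lies between
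$\Omega(L(f)+kn)$ and $\tO(L(f)+kn)$, where $\tO$ is taken with $s=L(f)$.
The same holds for resisting $k$ short circuits.
\end{corollary}

Our circuits use NOT gates in their interior.
These may fail like all other gates, but they are not available in the model
of~\cite{KLR,BEGY,EHK}, where only variables are negated.
We make no claim for that restricted model.

Section~\ref{sec:structure} describes how data is stored and moved.
Section~\ref{sec:simulation} defines the work period, and
Section~\ref{sec:faults} supplies the recovery procedure and the final vote.
The parts are assembled in Section~\ref{sec:proof}.

\section{Circuit Structure}\label{sec:structure}

\subsection{Parameters}

Let $\rho$ be the least power of $2$ with $\rho\ge\ell$, and let $J$ be the least
integer with $\rho^{J}>k$.
The \df{levels} are the numbers $K=1,\rho,\rho^{2},\dots,\rho^{J}$.
Level $K$ will cope with fewer than $K$ faults.
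Writing $K_{*}=\rho^{J}$, we have
\begin{equation}\label{eq:param}
  2\le\rho<2\ell,\qquad J\le2\rho,\qquad k<K_{*}\le\rho k .
\end{equation}
Let $\lambda\ge1$ be the least power of $2$ with $\lambda K_{*}^{2}\ge3s+2n$.
Then
\begin{equation}\label{eq:lambda}
  \lambda K_{*}^{2}=\tO(s+n+k^{2}).
\end{equation}

All levels use the same field $\F$, with $64K_{*}$ elements
$\alpha_{1},\alpha_{2},\dots$.
Tables of level $K$ are taken over the first $m=64K$ of them.
Fact~\ref{fact:RS} provides two circuits of size $\tO(K)$.
\begin{itemize}
\item $\Enc_{K}:\F^{K}\to\F^{m}$ computes the table of the polynomial of degree
  $<K$ with given values at $\alpha_{1},\dots,\alpha_{K}$.
  This map is linear, and we also denote its matrix by $\Enc_{K}$.
\item $\Dec_{K}:\F^{m}\to\F^{K}$ returns $p(\alpha_{1}),\dots,p(\alpha_{K})$
  whenever its input differs in at most $30K$ places from the table of a
  polynomial $p$ of degree $<3K$.
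  On other inputs it returns some element of $\F^{K}$.
\end{itemize}

\subsection{Workers and colonies}

Except for the final vote and the lowest level, our circuit is a union of
disjoint subcircuits called \df{workers}.
A worker that needs constants makes its own, as $x_{1}\wedge\neg x_{1}$ and
$x_{1}\vee\neg x_{1}$.
A worker is \df{spoiled} if it contains a fault.
We assume nothing about the output of a spoiled worker.
Clearly $t$ faults spoil at most $t$ workers.

\begin{definition}[Colony]
For $X\in\F^{K\times K}$ let $\widehat X=\Enc_{K}X\,\Enc_{K}^{T}$.
This is the table of the polynomial of degree $<K$ in each variable that has the
values $X$ on the first $K\times K$ points.

A \df{colony} of level $K$ is a bundle of wires carrying an $m\times m$ array
over $\F$.
It \df{holds $X$ with defect $\le t$} if it agrees with $\widehat X$ outside at
most $t$ rows.
It is \df{healthy} if it holds some $X$ with defect $<K$.
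\end{definition}

A string of $bK^{2}$ field elements, in particular a string of bits, is cut into
$b$ matrices and held by $b$ colonies.
The bad rows of different colonies need not be the same.
A colony holding a constant matrix is produced by one worker for each row, so it
is healthy if there are fewer than $K$ faults.

\subsection{Sweeps}

One operation will serve to remove errors, to move data within a colony, and to
pass from one level to another.
It is the row and column decoding of~\cite{Spi}, with a change of code added.
Call a linear map a \df{selection} if each of its output coordinates is either an
input coordinate or zero.

\begin{definition}[Sweep]
Let $K,K'$ be levels, $m=64K$, $m'=64K'$, and let $A,B:\F^{K}\to\F^{K'}$ be
selections.
The \df{$(A,B)$-sweep} of a colony of level $K$ has two stages.
\begin{enumerate}[1.]
\item For each of the $m$ columns, a worker applies
  $\Enc_{K'}\circ A\circ\Dec_{K}$ to it.
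  This gives an $m'\times m$ array.
\item For each of the $m'$ rows of that array, a worker applies
  $\Enc_{K'}\circ B\circ\Dec_{K}$ to it.
  This gives a colony of level $K'$.
\end{enumerate}
Its size is $\tO((K+K')^{2})$.
When $K'=K$ and $A,B$ are the identity, we speak of a \df{plain sweep}.
\end{definition}

\begin{lemma}[Sweep]\label{lem:sweep}
Suppose that the input agrees, outside at most $30K$ rows, with the table of a
polynomial $p$ of degree $<3K$ in each variable.
Let $X=(p(\alpha_{g},\alpha_{h}))_{g,h\le K}$.
If the sweep suffers $t\le30K$ faults, then its output holds $AXB^{T}$ with
defect $\le t$.
\end{lemma}

\begin{proof}
Put $M=\Enc_{K'}A$, and for $i\le m'$ let
$p_{i}(v)=\sum_{g\le K}M_{ig}\,p(\alpha_{g},v)$.
This polynomial has degree $<3K$.
If the worker of column $j$ is not spoiled, then it decodes correctly and writes
$p_{i}(\alpha_{j})$ into row $i$, for every $i$.
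So row $i$ of the intermediate array differs from the table of $p_{i}$ in at most
$t$ places.
The first $K$ values of $p_{i}$ form row $i$ of $MX$.
Hence the worker of row $i$, unless spoiled, outputs row $i$ of
$MXB^{T}\Enc_{K'}^{T}=\widehat{AXB^{T}}$.
\end{proof}

Note that the defect of the output depends only on the faults of the sweep
itself.

\section{The Simulation}\label{sec:simulation}

\subsection{Programs}

\begin{definition}[Program]
A \df{program} of length $S$ is a list $P$ of $S$ \df{instructions}.
Instruction $i$ has two \df{operands}, each of which is either a constant bit or
the index of an earlier instruction.
Its value is the NAND of the values of its operands.
The string of all $S$ values is the \df{trace} $\val(P)$.
\end{definition}

At level $K$ we deal with programs of length $\lambda K^{2}$.
On all levels an instruction is written in the same number $w=O(\ell)$ of bits,
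with each constant operand indicated by a flag and one value bit.
Thus on every level a program occupies $\lambda w$ colonies and a trace occupies
$\lambda$ colonies.

Let $K\ge\rho$ be a level, $K'=K/\rho$ and $S=\lambda K^{2}$.
Cut a program $P$ of length $S$ into $\rho^{2}$ \df{segments} of length
$\lambda K'^{2}$.

\begin{definition}[Progress]
A string $V\in\{0,1\}^{S}$ \df{satisfies} instruction $i$ if $V_{i}$ is the NAND
of its operands, where an index $j$ is given the value $V_{j}$.
The \df{progress} of $V$ is the largest $\pi\le\rho^{2}$ such that $V$ satisfies
all instructions of the first $\pi$ segments.
Equivalently, it is the largest $\pi$ such that $V$ agrees with $\val(P)$ on
these segments.

If $\pi<\rho^{2}$, call segment $\pi+1$ \df{current}, and define the following.
\begin{itemize}
\item $\Extract(P,V)$ is the current segment, made into a program of its own:
  each index $j$ pointing into an earlier segment is replaced by the constant
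  $V_{j}$, and the other indices are renumbered.
\item For $U\in\{0,1\}^{\lambda K'^{2}}$, the string $\Update(P,V,U)$ is $V$ with
  the current segment overwritten by $U$.
\end{itemize}
If $\pi=\rho^{2}$, then $\Extract(P,V)$ is the first segment and
$\Update(P,V,U)=V$.
\end{definition}

\begin{lemma}[Progress]\label{lem:progress}
For every $U$, the progress of $\Update(P,V,U)$ is at least that of $V$.
If $U=\val(\Extract(P,V))$ and $V\ne\val(P)$, then it is larger.
\end{lemma}

\begin{proof}
The segments before the current one are not changed.
On them $V$ agrees with $\val(P)$, so the constants substituted by $\Extract$ are
the right ones.
Therefore $\val(\Extract(P,V))$ is the part of $\val(P)$ in the current segment.
\end{proof}

\begin{lemma}[Circuits without faults]\label{lem:plain}
The maps $\Extract$ and $\Update$ have circuits of size $\tO(S)$ and depth
$\tO(1)$.
The map $P\mapsto\val(P)$ on programs of length $\lambda$ has a circuit of size
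$\tO(\lambda)$.
\end{lemma}

\begin{proof}
We first look up $V_{j}$ for all operands $j$ at once, in the usual way.
Sort the at most $2S$ requests together with the $S$ pairs $(j,V_{j})$ by the key
$j$, using Batcher's network~\cite{Bat}, with each pair preceding the requests
for it.
A parallel prefix computation carries each $V_{j}$ to these requests, and a
second sort returns them to their places.
This takes size $\tO(S)$ and depth $\tO(1)$.
Testing all instructions, finding the current segment, and selecting or
overwriting it can be done within the same bounds.

To evaluate a program of length $T\le\lambda$, a power of $2$, evaluate its first
half, substitute the values into the second half by one such lookup, and evaluate
the second half.
Each of the $\log_{2}\lambda=O(\ell)$ rounds of this recursion contributes
$\tO(\lambda)$ gates.
\end{proof}

\subsection{Shallow computations on colonies}

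By an \df{arithmetic circuit} we mean one whose gates compute functions
\[
  (u,v)\mapsto a_{0}+a_{1}u+a_{2}v+a_{3}uv
\]
with coefficients in $\F$.
On the values $0,1$ these include all Boolean gates.
Also, $O(\ell)$ such gates compute $u\mapsto u^{|\F|-1}$, which turns every field
element into a bit and leaves bits unchanged.
The next lemma is a worst-case form of Spielman's simulation~\cite{Spi}.

\begin{lemma}[Shallow computation]\label{lem:shallow}
Let $G$ be an arithmetic circuit of depth $D\ge1$, with $T$ gates, inputs and
outputs in all.
Suppose that the numbers of inputs and of outputs are positive multiples of
$K^{2}$.
There is a circuit of size $\tO(TD\log^{2}T)$ with the following property.
If it receives healthy colonies of level $K$ holding a string $y$, and suffers
fewer than $K$ faults, then it returns healthy colonies holding $G(y)$.
\end{lemma}

\begin{proof}
Consider an array $Z$ of $N=2^{\nu}$ field elements, indexed by
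$v\in\{0,1\}^{\nu}$.
An \df{elementary step} in direction $i$ replaces it by
\begin{equation}\label{eq:step}
  a_{0}+a_{1}Z+a_{2}Z'+a_{3}ZZ',\qquad\text{where } Z'(v)=Z(v\oplus e_{i}).
\end{equation}
Here $a_{0},\dots,a_{3}$ are constant arrays, $e_{i}$ is the $i$th unit vector,
and the operations are entrywise.

We first express $G$ by $O(D\log^{2}T)$ elementary steps, with $N=O(T)$.
Insert trees of copying gates, so that every input has one outgoing wire and
every gate at most two.
The size stays $O(T)$ and the depth becomes $O(D\log T)$.
Each wire whose value has been computed but not yet used occupies one entry of
$Z$; we take $N$ large enough to leave a free entry for every missing operand.
One elementary step can exchange any set of pairs $\{v,v\oplus e_{i}\}$.
So by the Bene\v{s} network~\cite{Ben}, $2\nu-1$ steps perform any fixed
permutation of the entries.
To execute the gates of a given depth, permute the operands of each of them into
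a pair $\{v,v\oplus e_{1}\}$.
One more step writes the value of each gate into both entries of its pair, which
now stand for its outgoing wires, and leaves the other entries alone.
A last permutation puts the outputs in place.

Now keep $Z$ in $N/K^{2}$ colonies, starting with the input colonies and colonies
holding zero.
The bits of $v$ give the number of the colony, the row and the column.
Suppose that $Z$ is held by healthy colonies.
If bit $i$ belongs to the number of the colony, then the same colonies hold $Z'$,
in a different order.
Otherwise $Z'$ is obtained by sweeps in which $A$ or $B$ is a permutation, and
these colonies are healthy by Lemma~\ref{lem:sweep}.

Next, for each colony, one worker per row evaluates~\eqref{eq:step} entrywise on
the colonies of $Z$ and $Z'$, with the encodings $\widehat{a_{0}},\dots,
\widehat{a_{3}}$ of the corresponding constant matrices built into it.
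Discard the bad rows of the two colonies and the rows of spoiled workers, fewer
than $3K$ rows in all.
On the others, the result is the table of a polynomial of degree at most $3(K-1)$
in each variable, whose first $K\times K$ values are the new entries of $Z$.
A plain sweep makes this a healthy colony.
An elementary step thus costs $\tO(N)$ gates.
\end{proof}

\subsection{The work period}\label{sec:period}

\begin{definition}[Evaluator]
A circuit is an \df{evaluator of level $K$} if the following holds.
Whenever it receives healthy colonies of level $K$ holding a program $P$ of
length $\lambda K^{2}$, and suffers fewer than $K$ faults, it returns healthy
colonies holding $\val(P)$.
\end{definition}

We define circuits $E_{K}$, which will be shown to be evaluators.
On level $1$ there are no faults to resist, and all entries of a healthy colony
equal the element it holds.
So $E_{1}$ reads one entry of each colony, applies the second circuit of
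Lemma~\ref{lem:plain}, and copies each resulting bit into all entries of a
colony.

Let $K\ge\rho$ and $K'=K/\rho$.
The \df{corner} of a $K\times K$ matrix is its leading $K'\times K'$ submatrix.
The circuit $E_{K}$ maintains a string $V\in\{0,1\}^{\lambda K^{2}}$, initially
zero, in $\lambda$ colonies.
It consists of $\rho^{2}+\rho$ consecutive \df{work periods}, and its output is
the last value of $V$.
Every work period reads the input colonies holding $P$, and the colonies holding
$V$ that were left by its predecessor.
It has the following phases.
\begin{enumerate}[1.]
\item\label{ph:extract}
  \emph{Extraction.}
  Using Lemma~\ref{lem:shallow}, compute $\Extract(P,V)$.
  This program makes up $\lambda w$ matrices of size $K'\times K'$.
  Place each in the corner of a separate $K\times K$ matrix, with zeros elsewhere.
\item\label{ph:down}
  \emph{Descent.}
  Sweep each of these colonies to level $K'$, with $A=B$ keeping the first $K'$
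  coordinates.
\item\label{ph:attempt}
  \emph{Attempt.}
  Apply a fresh copy of $E_{K'}$.
\item\label{ph:up}
  \emph{Ascent.}
  Sweep each of the $\lambda$ resulting colonies to level $K$, with $A=B$
  appending zeros.
\item\label{ph:recover}
  \emph{Recovery.}
  Apply to each of them the procedure of Section~\ref{sec:recovery}.
\item\label{ph:update}
  \emph{Update.}
  Using Lemma~\ref{lem:shallow}, apply $u\mapsto u^{|\F|-1}$ to the entries of
  the corners, obtaining a string $U$ of bits, and replace $V$ by
  $\Update(P,V,U)$.
\end{enumerate}

\section{Faults}\label{sec:faults}

\begin{definition}[Burst]
A work period of $E_{K}$ has a \df{burst} if its
phases~\ref{ph:down}--\ref{ph:up} together suffer at least $K'$ faults.
\end{definition}

A burst can do two kinds of harm.
It can produce wrong values, which by Lemma~\ref{lem:progress} only delays the
computation.
It can also produce arrays that hold no matrix at all.
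This is more serious: Lemma~\ref{lem:shallow} says nothing about such inputs, so
the update could destroy the part of $V$ that is already correct.
The recovery procedure prevents this.

\subsection{Recovery procedure}\label{sec:recovery}

The input is an arbitrary $m\times m$ array $W$, where $m=64K$.
Each of the first four stages has $m$ workers.
\begin{enumerate}[1.]
\item Worker $i$ applies $\Enc_{K}\circ\Dec_{K}$ to row $i$ of $W$.
  The results are the rows of an array $R$.
\item Worker $j$ applies $\Enc_{K}\circ\Dec_{K}$ to column $j$ of $R$.
  The results are the columns of an array $C$.
\item Worker $i$ outputs one bit, raising an \df{alarm} if the $i$th rows of $R$
  and $C$ differ in at least $K$ places.
\item Worker $i$ reads all $m$ bits of stage 3.
  If there are fewer than $2K$ alarms, it outputs row $i$ of $R$.
  Otherwise it outputs a row of zeros.
\item The resulting array undergoes a plain sweep.
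\end{enumerate}
The size of this circuit is $\tO(K^{2})$.

\begin{lemma}[Recovery]\label{lem:recovery}
Suppose that the recovery procedure suffers fewer than $K$ faults.
\begin{enumerate}[\upshape (a)]
\item Whatever $W$ is, the output is a healthy colony.
\item If $W$ holds $X$ with defect $<K$, then so does the output.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t_{i}$ be the number of spoiled workers in stage $i$, so that
$t_{1}+\dots+t_{4}<K$.
The symbols $R,C$ and the word ``alarm'' refer to the values actually present on
the wires.
All unspoiled workers of stage 4 read the same bits, so they make the same
decision.

(a) If there are at least $2K$ alarms, then the output of stage 4 holds the zero
matrix with defect $\le t_{4}$, and Lemma~\ref{lem:sweep} applies.

Assume that there are fewer than $2K$ alarms.
Then $R$ and $C$ differ in $K$ or more places on fewer than $2K+t_{3}$ rows.
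Form $R^{\circ}$ and $C^{\circ}$ by putting zeros in the rows of $R$, and the
columns of $C$, that were written by spoiled workers.
Every row of $R^{\circ}$ and every column of $C^{\circ}$ is the table of a
polynomial of degree $<K$.
The number of entries in which these two arrays differ is less than
\[
  (2K+t_{3})m+Km+(t_{1}+t_{2})m<4Km=m^{2}/16 .
\]
Apply Fact~\ref{fact:PS} with $\delta=1/4$ and $d=K-1$.
It gives a matrix $X$ such that $\widehat X$ differs from $R^{\circ}$ in at most
$m^{2}/8=8Km$ entries.
A row in which they differ at all contains more than $m-K=63K$ differences.
So there are fewer than $9K$ such rows.
The output of stage 4 therefore holds $X$ with defect less than
$9K+t_{1}+t_{4}<10K$, and Lemma~\ref{lem:sweep} applies again.

(b) The array $R$ agrees with $\widehat X$ outside a set $I$ of fewer than
$K+t_{1}$ rows.
Hence every unspoiled worker of stage 2 outputs a column of $\widehat X$.
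In a row outside $I$, the arrays $R$ and $C$ then differ in at most $t_{2}<K$
places.
The number of alarms is at most $|I|+t_{3}<2K$.
So the output of stage 4 holds $X$ with defect at most $|I|+t_{4}<2K$, and we
conclude by Lemma~\ref{lem:sweep}.
\end{proof}

\subsection{The final vote}

Up to this point the faults were arbitrary.
Their being short circuits matters only when many copies of the result are to be
reduced to one.
We use the following observation repeatedly: if all inputs of a circuit of AND
and OR gates equal $b$, then so does its output, under any number of short
circuits.
The gate used in the next proof is due to~\cite{KLM}.

\begin{lemma}[Vote]\label{lem:vote}
For every power of two $K$ there is a circuit $Y_{K}$ of size $O(K^{2})$, with
$2K-1$ inputs, that has the following property for $b=0,1$.
If the number of inputs different from $b$ and the number of short circuits add
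up to less than $K$, then the output is $b$.
\end{lemma}

\begin{proof}
Define $H_{1}(u,v)=u\wedge v$ and
$H_{2K}(u,v)=H_{K}(H_{K}(u,v),H_{K}(u,v))$, with three separate copies of
$H_{K}$.
Then $H_{K}$ has $3^{\log_{2}K}\le K^{2}$ gates, and it computes $u\wedge v$
under fewer than $K$ short circuits.
Indeed, let $H_{2K}$ suffer fewer than $2K$ of them.
If both inner copies give the right value, the observation applies to the outer
one.
If an inner copy gives the wrong value, then $u\wedge v=0$ by the observation,
and this copy has at least $K$ faults.
The two other copies then work correctly, and the output is $0$.
The dual construction handles $u\vee v$.
Substituting these circuits for the four gates of
$(u\wedge v)\vee((u\vee v)\wedge z)$ gives a circuit $M_{K}$ of AND and OR gates
that computes the majority of three bits under fewer than $K$ short circuits.

Let $Y_{1}$ be a wire.
The circuit $Y_{2K}$ has three disjoint branches, which feed $M_{K}$.
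A branch has $2K-1$ workers of size $O(K)$, each computing the majority of all
$4K-1$ inputs, followed by a copy of $Y_{K}$.
The sizes satisfy $|Y_{2K}|\le3|Y_{K}|+O(K^{2})$, so $|Y_{K}|=O(K^{2})$.

Under the hypothesis for $Y_{2K}$, the majority of the inputs is $b$.
By induction, a branch with fewer than $K$ faults outputs $b$.
If all branches output $b$, then so does $M_{K}$, by the observation.
Otherwise one branch has at least $K$ faults.
Then the other two branches and $M_{K}$ have fewer than $K$ each, and the output
is again $b$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

\subsection{The hierarchy}

\begin{lemma}[Simulation]\label{lem:simulation}
For every level $K$, the circuit $E_{K}$ is an evaluator of level $K$, and has
size $\tO(\lambda K^{2})$.
\end{lemma}

\begin{proof}
Both claims hold for $K=1$ by Lemma~\ref{lem:plain}.
Let $K\ge\rho$, and assume that $E_{K'}$ is an evaluator.
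Suppose that $E_{K}$ receives healthy colonies holding $P$ and suffers fewer than
$K$ faults.
Then Lemmas~\ref{lem:shallow} and~\ref{lem:recovery} are applicable in every work
period.

We claim that at the start of each work period, $V$ is a string of bits held by
healthy colonies.
This is true for the first one.
If it is true for some work period, then phase~\ref{ph:extract} returns healthy
colonies holding $\Extract(P,V)$.
Whatever happens in phases~\ref{ph:down}--\ref{ph:up}, the colonies leaving
phase~\ref{ph:recover} are healthy, by Lemma~\ref{lem:recovery}(a).
So phase~\ref{ph:update} returns healthy colonies holding $\Update(P,V,U)$ for
some string of bits $U$.
This proves the claim, and by Lemma~\ref{lem:progress} the progress of $V$ never
decreases.

Consider a work period without a burst.
By Lemma~\ref{lem:sweep}, the descent returns colonies holding $\Extract(P,V)$
with defect $<K'$, that is, healthy colonies of level $K'$.
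The copy of $E_{K'}$ has fewer than $K'$ faults, so it returns healthy colonies
holding the trace of this program.
By Lemma~\ref{lem:sweep} again, the ascent returns healthy colonies of level $K$
with this trace in their corners.
By Lemma~\ref{lem:recovery}(b), recovery preserves it.
Thus $U=\val(\Extract(P,V))$, and the progress increases unless $V=\val(P)$
already.

Since $K=\rho K'$, fewer than $\rho$ work periods have a burst.
More than $\rho^{2}$ have none, so at the end $V=\val(P)$.

It remains to bound the size.
By Lemmas~\ref{lem:plain} and~\ref{lem:shallow} and the sizes of sweeps and
recovery, there is an absolute constant $c$ such that a work period has at most
$\lambda K^{2}\ell^{c}$ gates outside its copy of $E_{K'}$.
The same allowance covers the initial colonies of $V$ if $c$ is large enough.
Put $z_{K}=|E_{K}|/(\lambda K^{2})$.
As $K^{2}=\rho^{2}K'^{2}$, we get
\[
  z_{K}\le\frac{\rho^{2}+\rho}{\rho^{2}}\,z_{K'}+(\rho^{2}+\rho)\ell^{c}
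       \le\Bigl(1+\frac1\rho\Bigr)z_{K'}+2\rho^{2}\ell^{c}.
\]
There are at most $J\le2\rho$ steps in this recursion, and
$(1+1/\rho)^{2\rho}<e^{2}$.
Hence $z_{K}\le e^{2}(z_{1}+2J\rho^{2}\ell^{c})=\tO(1)$.
\end{proof}

\subsection{Finishing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K=K_{*}$ and $m=64K$, and suppose that there are at most $k<K$ faults.

Write the given circuit, together with its input, as a program $P_{x}$.
For each variable use the instruction with constant operands $x_{i}$ and $1$,
followed by one that negates it.
Each gate takes at most three instructions.
Pad the result to length $\lambda K^{2}$.
One bit of $\val(P_{x})$, at a fixed position, is $f(x)$.
The string describing $P_{x}$ is fixed except for $n$ bits, which are
$x_{1},\dots,x_{n}$.

\emph{Encoding the input.}
Let $X$ be one of the $\lambda w$ matrices of this string, and let $n_{X}$ of its
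entries be variables.
For each $i\le m$, a separate worker computes row $i$ of $\widehat X$ directly
from $x$.
It first computes row $i$ of $\Enc_{K}X$.
The $h$th entry of this row is a constant plus a fixed linear combination of the
variables in column $h$ of $X$.
It then applies $\Enc_{K}$ to the row.
The worker has size $\tO(n_{X}+K)$, and the resulting colony is healthy.
Since $\sum_{X}n_{X}=n$, this stage has size $\tO(Kn+\lambda K^{2})$.

\emph{Evaluation.}
Apply $E_{K}$.
By Lemma~\ref{lem:simulation}, it has size $\tO(\lambda K^{2})$ and returns
healthy colonies holding $\val(P_{x})$.

\emph{Decoding the output.}
One of these colonies holds a matrix $X$ with $X_{gh}=f(x)$, for fixed $g,h$.
For each of its columns, a worker applies $\Dec_{K}$ and outputs coordinate $g$.
These $m$ outputs differ in fewer than $K$ places from row $g$ of $\widehat X$.
Each of $2K-1$ further workers applies $\Dec_{K}$ to them, and outputs the bit in
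coordinate $h$.
Every unspoiled one among these outputs $f(x)$.
This stage has size $\tO(K^{2})$.

For (a), keep $2k+1$ of the last workers; at most $k$ of them are spoiled.
For (b), feed all $2K-1$ into the circuit $Y_{K}$ of Lemma~\ref{lem:vote}.
The number of its wrong inputs and the number of its own faults add up to at most
$k<K$, so it outputs $f(x)$.
In both cases the total size is $\tO(Kn+\lambda K^{2})$, which is
$\tO(s+kn+k^{2})$ by~\eqref{eq:param} and~\eqref{eq:lambda}.
\end{proof}

\begin{remark}
The term $kn$ comes only from encoding the input.
If $x$, padded with zeros, is supplied in healthy colonies of level $K_{*}$, then
Lemma~\ref{lem:shallow} produces those of $P_{x}$, and the size is
$\tO(s+n+k^{2})$.
With encoded input, therefore, every circuit of size $s\ge n$ can be protected
against $\sqrt{s}$ worst-case faults at polylogarithmic overhead.
\end{remark}

The lower bounds are elementary; we include them for completeness.

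\begin{proof}[Proof of Corollary~\ref{cor:opt}]
In the given range $k^{2}\le kn+L(f)$, so the upper bounds follow from
Theorem~\ref{thm:main}.
A tolerant circuit computes $f$ in the absence of faults, after a majority
circuit of size $O(k)$ is added in the case of masking.
So its size is $\Omega(L(f))$, a masking circuit having at least $2k+1$ gates.
We show that its size is also at least $(k+1)n/2$.

Consider masking.
Choose inputs $x,x'$ that differ only in coordinate $i$ and have $f(x)\ne f(x')$.
If at most $k$ gates read $x_{i}$, then on input $x$ the adversary can give these
gates their fault-free values on $x'$.
All gates then have their values on $x'$, and the majority of the outputs is
wrong.
So every variable is read by more than $k$ gates, and a gate reads at most two
variables.

Consider short circuits.
Call a node \df{$i$-pure} if $x_{i}$ is the only variable from which it can be
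reached.
Call a gate an \df{$i$-gate} if it has two inputs, exactly one of which is
$i$-pure.
The output is not $i$-pure, since $n\ge2$.
On every path from $x_{i}$ to the output, the first node that is not $i$-pure is
an $i$-gate, entered through its pure input.
Short-circuiting every $i$-gate to its other input therefore makes the output
independent of $x_{i}$.
So there are more than $k$ such gates for every $i$, and a gate is an $i$-gate for
at most two values of $i$.
\end{proof}

\section{Conclusions and future work}

We have shown that $k$ worst-case faults do not require $k$-fold repetition, even
in a completely sequential computation.
For $k\le\max(n,\sqrt{L(f)})$ this determines the size of fault-tolerant circuits
for every function $f$, up to a polylogarithmic factor.
Each level of the construction keeps a well-protected trace, lets a less
protected level extend it, and recovers from the few bursts that defeat that
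level.

For larger $k$ we do not know the optimal size.
The term $k^{2}$ comes from the square shape of the colonies and from the
counting of alarms by every worker, and it may well be reducible.
For short circuits, a full answer would have to include the size needed for the
AND of two bits, which was left open in~\cite{KLM}.

The construction does not preserve depth, and we have not tried to reduce the
exponent of the logarithm.
It also depends on interior negations, which let the circuit notice a failure and
choose its next segment accordingly.
It would be interesting to know whether the product $ks$ can be avoided when only
the variables may be negated.

\end{document}
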